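\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Cc}{\mathcal C}
\newcommand{\sU}{\mathscr U}
\newcommand{\LL}{\mathrm L}
\newcommand{\ot}{\mathbin{\overline\otimes}}
\newcommand{\ca}{\curvearrowright}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
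\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Group bases of property (T) factors\\ and their outer automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Jones conjectured that $\Out(\LL(G))\cong\Char(G)\rtimes\Out(G)$ for every ICC group $G$ with property (T). We show that this formula fails in every possible way: each pair of countable groups $Q_0\le Q$ is realized as $\Out(G)\le\Out(\LL(G))$ for a perfect ICC group $G$ with property (T). For a family of property (T) factors, we also determine all groups that give rise to them. It follows that, for every $n\ge1$, some property (T) factor is the von Neumann algebra of exactly $n$ groups, and that Jones' formula can fail for a W$^*$-superrigid group.
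\end{abstract}

\tableofcontents

\section{Introduction}

The von Neumann algebra $\LL(G)$ of a countable group $G$ is generated by the left regular representation $(u_g)_{g\in G}$. For $G\neq\{1\}$, it is a II$_1$ factor precisely when all nontrivial conjugacy classes of $G$ are infinite (ICC). A character $\rho\in\Char(G)=\mathrm{Hom}(G,\T)$ and an automorphism $\delta$ of $G$ define an automorphism $u_g\mapsto\rho(g)u_{\delta(g)}$ of $\LL(G)$. This gives a homomorphism
\begin{equation}\label{J}
\Char(G)\rtimes\Out(G)\longrightarrow\Out(\LL(G)),
\end{equation}
which is injective when $G$ is ICC \cite[Proposition 7.8]{CIOS2}. Kazhdan's property (T) bounds both the target of this map and the number of groups with a given factor.

\begin{thm}[Connes \cite{Co80}, Popa \cite{Po07a}]\label{count}
Let $G$ be an ICC group with property (T). Then $\Out(\LL(G))$ is countable, and there are at most countably many groups $H$ with $\LL(H)\cong\LL(G)$.
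\end{thm}

Two conjectures predicted much more.

\begin{conj}\label{CJ}
Let $G$ be an ICC group with property (T).
\begin{enumerate}
\item[(a)] {\rm(Connes \cite{Co82})} $G$ is W$^*$-superrigid: $\LL(H)\cong\LL(G)$ implies $H\cong G$.
\item[(b)] {\rm(Jones \cite[Problem 8]{Jo00})} The map \eqref{J} is surjective.
\end{enumerate}
\end{conj}

Chifan, Ioana, Osin and Sun found the first groups satisfying (a) in \cite{CIOS1}. In \cite{CIOS2}, they realized every countable group as $\Out(\LL(G))$ for a group $G$ satisfying (b). Both statements are now known for ICC groups commensurable with property (T) lattices over local fields of characteristic zero \cite{OAI26b}.

In general, (a) is false. Counterexamples were found in 2026 by OpenAI \cite{OAI26a}, who obtained an infinite family of groups with the same factor, and by Zhou \cite{Zh26}; see also \cite{An26}. They also refute (b), as one sees by flipping the tensor factors of $\LL(G_1\times G_2)$ when $\LL(G_1)\cong\LL(G_2)$ and $G_1\not\cong G_2$. These works construct particular isomorphisms and do not classify all of them. To our knowledge, $\Out(\LL(G))$ has not been computed for any group violating (b), and the list of groups with a given property (T) factor has been determined only when it has one member. This leaves open the question of what should replace Conjecture \ref{CJ}.

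\begin{prob}\label{prob}
Let $G$ range over the ICC groups with property (T). Which inclusions of countable groups occur in \eqref{J}? How many groups $H$ can satisfy $\LL(H)\cong\LL(G)$?
\end{prob}

We answer both questions: there is no restriction beyond Theorem \ref{count}.

\begin{thm}\label{A}
For every countable group $Q$ and every subgroup $Q_0\le Q$, there are a perfect ICC group $G$ with property (T) and an isomorphism $\Out(\LL(G))\cong Q$ that carries $\Out(G)$ onto $Q_0$.
\end{thm}

The case $Q_0=Q$ is the main theorem of \cite{CIOS2}. At the other extreme, $\Out(\LL(G))$ can be any countable group while $G$ has neither outer automorphisms nor nontrivial characters.

\begin{thm}\label{B}
For every integer $n\ge1$, there is a II$_1$ factor $\M$ with property (T) such that, up to isomorphism, exactly $n$ groups $H$ satisfy $\LL(H)\cong\M$.
\end{thm}

Moreover, for an individual group, neither part of Conjecture \ref{CJ} implies the other.

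\begin{thm}\label{C}
There are perfect ICC groups $G$ and $G'$ with property (T) and $\Out(G)=\Out(G')=\{1\}$ such that:
\begin{enumerate}
\item[(a)] $G$ is W$^*$-superrigid, and $\Out(\LL(G))\cong\mathbb Z/2\mathbb Z$;
\item[(b)] $\Out(\LL(G'))=\{1\}$, and exactly two groups have von Neumann algebra $\LL(G')$.
\end{enumerate}
\end{thm}

All our factors have trivial fundamental group. They therefore leave open Popa's conjecture \cite{Po07a} that this holds for all ICC groups with property (T). Suzuki \cite{Su26} recently showed that it can fail for twisted group factors.

\section{Outline of the paper}

\subsection{Group bases}

The two parts of Problem \ref{prob} concern a single group action.

\begin{defn}
A \emph{group basis} of a tracial von Neumann algebra $\M$ is a subgroup $H\le\sU(\M)$ that is an orthonormal basis of $\LL^2(\M)$. We write $\mathfrak B(\M)$ for the set of unitary conjugacy classes $[H]$ of group bases.
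\end{defn}

A group basis $H$ identifies $\M$ with $\LL(H)$. For a II$_1$ factor $\M$, the group $\Out(\M)$ acts on $\mathfrak B(\M)$. An isomorphism between two group bases extends to an automorphism of $\M$. Together with the injectivity of \eqref{J}, this shows:
\begin{equation}\label{dict}
\parbox{0.85\textwidth}{the orbits of $\Out(\M)\ca\mathfrak B(\M)$ correspond to the isomorphism classes of groups $H$ with $\LL(H)\cong\M$, and the stabilizer of $[H]$ is $\Out(H)$.}
\end{equation}
Our main result is the following. As usual, $\mathcal F(\M)$ denotes the fundamental group.

\begin{thm}\label{main}
Let $Q$ be a countable group acting on a nonempty countable set $S$. There are a II$_1$ factor $\M$ with property (T) and perfect group bases $G_\beta$ of $\M$, indexed by the finite subsets $\beta\subset S$, such that:
\begin{enumerate}
\item[(a)] $\Out(\M)\cong Q$ and $\mathcal F(\M)=\{1\}$;
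\item[(b)] the map $\beta\mapsto[G_\beta]\in\mathfrak B(\M)$ is injective and $Q$-equivariant;
\item[(c)] if $Q$ and $S$ are finite, this map is bijective.
\end{enumerate}
\end{thm}

We do not know whether (c) holds for all $Q$ and $S$. One consequence of (b) is that $\LL(G)$ need retain no information at all about $\Out(G)$.

\begin{cor}\label{family}
For every sequence $(Q_n)$ of countable groups, there are ICC groups $G_n$ with property (T) such that $\Out(G_n)\cong Q_n$ and all the factors $\LL(G_n)$ are isomorphic.
\end{cor}

\subsection{Algebraic actions and group factors}

The proof separates into a problem about abelian von Neumann algebras and a rigidity theorem. Let a countable group $\wt\Lambda=\Lambda\rtimes Q$ act by automorphisms on a countable abelian group $A\ne0$. Let $\sigma$ be the induced action on $\A=\LL(A)$.

\begin{defn}
The action is \emph{admissible} if:
\begin{enumerate}
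\item[(A1)] $\Lambda$ acts faithfully on $A$, and its orbits in $A\setminus\{0\}$ are infinite;
\item[(A2)] $A\rtimes\Lambda$ has property (T);
\item[(A3)] every unitary $1$-cocycle for $\Lambda\ca\A$ or for $\Lambda\ca\A\ot\A$ is a coboundary.
\end{enumerate}
An \emph{invariant basis} is a $\Lambda$-invariant group basis of $\A$. We write $\Cc$ for the group of trace preserving automorphisms of $\A$ that commute with $\Lambda$.
\end{defn}

The group $\Cc\rtimes Q$ acts on the set of invariant bases.

\begin{thm}\label{reduction}
For every admissible action, there is an extension $W$ of $\Lambda$ with perfect kernel such that $G=A\rtimes W$ is ICC, has property (T), and $\M=\LL(G)$ satisfies:
\begin{enumerate}
\item[(a)] $\Out(\M)\cong\Cc\rtimes Q$ and $\mathcal F(\M)=\{1\}$;
\item[(b)] $A'\mapsto[A'W]$ is an equivariant injection from the invariant bases to $\mathfrak B(\M)$;
\item[(c)] this injection is bijective if $\wt\Lambda$ embeds in a finitely presented group.
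\end{enumerate}
\end{thm}

The group $W$ is a wreath-like product from \cite{CIOS2}. For (c), we must show that an unknown group basis has a large abelian normal subgroup. The main tool is the following general result. Recall that the comultiplication of $\LL(H)$ is given by $\Delta(v_h)=v_h\otimes v_h$, where $(v_h)_{h\in H}$ are the canonical unitaries.

\begin{thm}\label{radical}
Let $H$ be an ICC group with amenable radical $\Sigma$, and let $\Pp\subset\LL(H)$ be a Cartan subalgebra. If $\Delta(\Pp)$ can be unitarily conjugated into $\Pp\ot\Pp$, then $\Pp\prec\LL(\Sigma)$ and $\LL(\Sigma)'\cap\LL(H)\subset\LL(\Sigma)$.
\end{thm}

In Section \ref{S:alg}, we construct admissible actions whose invariant bases can be listed. Symmetric matrices over $\F_2$ carry two natural group structures, related by a quadratic change of variables. We place one copy of this space at each point of $S$ and prove that an invariant basis switches structure at finitely many points.

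Quadratic changes of variables underlie the counterexamples of \cite{OAI26a,Zh26}, and our proof of property (T) adapts the estimate for Boolean polynomials in \cite{Zh26}. Non-affine polynomial conjugacies of algebraic actions appeared earlier in \cite{Bh03}. The use of the comultiplication and cocycle superrigidity follows \cite{IPV13,CIOS1,CIOS2}.

\section{Algebraic actions with prescribed invariant bases}\label{S:alg}

\subsection{The construction}

Let $\F=\F_2$. Tensor products of vector spaces are taken over $\F$. Put $D=\F[t]^3$, with its monomial basis, and $\Theta=\SL_3(\F[t])$. The group $\Theta$ is perfect, has property (T), and has infinite orbits on $D\setminus\{0\}$. Let $t^*$ be the backward shift on $\F[t]$, and let $R_0$ be the algebra of $3\times3$ matrices over the algebra generated by $t$ and $t^*$. It is finitely generated and contains $\Theta$, as well as all matrix units $e_{ij}$ of $D$.

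Fix $Q\ca S$. Let $\Omega=S$ if $S$ is finite, and let $\Omega=S\cup\{\infty\}$ be the one-point compactification otherwise. We write $C(\Omega,E)$ for the locally constant functions from $\Omega$ to $E$. The group $Q$ acts on these by translation.

\begin{lem}
There is a finitely generated unital algebra $R_1$ of operators on $C(\Omega,D)$ that acts pointwise, is normalized by $Q$, and contains both $R_0$ and all operators $1_Oe_{ij}$ with $O\subset\Omega$ clopen.
\end{lem}

\begin{proof}
If $S$ is finite, take $R_1=\F^S\otimes R_0$. Suppose that $S$ is infinite.

It is well known that any sequence $(r_n)_{n\ge0}$ of operators on $D$ lies in a finitely generated algebra. Indeed, number the basis $e_1,e_2,\dots$, put $ae_i=e_{2i-1}$ and $be_i=e_{2i}$, and let $a^*,b^*$ be the transposes. Then $x=\sum_nb^nar_na^*b^{*n}$ is well defined, and $r_n=a^*b^{*n}xb^na$.

Now index the basis of $D$ by $S$, and let $\rho$ be the resulting permutation representation of $Q$. Choose a finitely generated algebra $R'$ of operators on $D$ containing $R_0$ and $\rho(Q)$. Define an operator $p$ on $C(\Omega,D)$ by $(pf)(s)=e_{ss}f(s)$ and $(pf)(\infty)=0$. We have $qpq^{-1}=\rho(q)^{-1}p\rho(q)$ for $q\in Q$, and $e_{is}pe_{sj}=1_{\{s\}}e_{ij}$. Hence $R'$ and $p$ generate an algebra with the required properties.
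\end{proof}

The algebra $R=R_1\otimes R_0$ acts faithfully on $C(\Omega,D\otimes D)$. This module is generated by a constant function $e$. Set
$$V=\F^6\otimes D\otimes D,\qquad Z=C(\Omega,V),\qquad \Lambda=\EL_6(R).$$
The group $\Lambda$ is perfect and has property (T) \cite{EJ10}. It acts on $Z$ pointwise, by maps $g(s)\in\mathrm{GL}(V)$, and is normalized by $Q$. We consider two modules:
\begin{itemize}
\item $A=C(\Omega,\Sym^2V)$, where $\Sym^2V$ is the symmetric quotient of $V\otimes V$;
\item for $S=\{1,2\}$ and $Q=\{1\}$, the module $A^\flat=V\oplus V\oplus(V\otimes V)$, on which $g\in\Lambda$ acts by $\big(g(1),g(2),g(1)\otimes g(2)\big)$.
\end{itemize}
Both contain $Z$, which embeds in $A$ by $z\mapsto z^2$. We will use the following subgroups of $\Lambda$.

(L1) Let $\SL_\infty(V)$ be generated by the elementary transvections for the basis of $V$. It is transitive on linearly independent $m$-tuples, for each $m$. Since $R$ contains all matrix units multiplied by $1_O$, the group $\Lambda$ contains $C(\Omega,\SL_\infty(V))$.

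(L2) The subgroups $\Lambda_1=\EL_6(R_1\otimes1)$ and $\Lambda_2=\EL_6(1\otimes R_0)$ generate $\Lambda$, by the Steinberg commutator relations. Let $\Theta_1$ and $\Theta_2$ be the copies of $\Theta$ acting on the first and on the second factor $D$ of $V$. Since $\Theta$ is perfect, Whitehead's lemma gives $\Theta_i\le\Lambda_i$. Moreover, $\Theta_1$ commutes with $\Lambda_2$, and $\Theta_2$ commutes with $\Lambda_1$.

The \emph{support} of $x\in\Sym^2V$ is the smallest subspace $E\le V$ with $x\in\Sym^2E$. It is finite. So if $x$ has finite orbit under a group of linear maps of $V$, then so does every vector of its support. The same applies to the left and right supports of an element of $V\otimes V$. In particular,
\begin{equation}\label{wm}
\text{$\Theta_1$ and $\Theta_2$ have infinite orbits on the nonzero elements of $A$ and of $A^\flat$.}
\end{equation}

\subsection{Property (T) and cocycles}

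We use the elementary fact that a nonzero polynomial function of degree at most two on a finite $\F$-vector space is nonzero on at least a quarter of the points.

\begin{prop}\label{adm}
The actions on $A$ and $A^\flat$ are admissible. Neither module has a nontrivial $\Lambda$-invariant character.
\end{prop}

\begin{proof}
We write $A$ for either module. Condition (A1) follows from \eqref{wm} and the inclusion $Z\le A$.

\emph{Proof of (A2).} Define $d\colon Z\times Z\to A$ by $d(z,z')=zz'$ in the first case, and by $d(z,z')=(z,z(1)\otimes z'(2))$ in the second. This map is equivariant, its third differences vanish, and its image spans $A$.

View elements of $Z\times Z$ as $6\times2$ matrices over $Re$. All matrices having $(e,0)$ and $(0,e)$ among their rows lie in a single $\Lambda$-orbit, by row operations. Fix such a matrix $x_0$, and put $a_0=d(x_0)$. Given $x\in Z\times Z$, choose $w_1,w_2,w_3$ so that $w_i$ is supported on rows $2i-1$ and $2i$, and these rows of $x+w_i$ are $(e,0)$ and $(0,e)$. Then
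$$d(x)=\sum_{\emptyset\ne T\subset\{1,2,3\}}d\Big(x+\sum_{i\in T}w_i\Big)$$
is a sum of seven translates of $a_0$. Taking $x=0$ shows that every invariant character is trivial on $a_0$, and hence on $A$.

Let $\pi$ be a unitary representation of $A\rtimes\Lambda$ with almost invariant vectors. As $\Lambda$ has property (T), there is a $\Lambda$-invariant unit vector $\xi$ with $\|\pi(a_0)\xi-\xi\|\le1/8$. Thus $\|\pi(d(x))\xi-\xi\|\le7/8$ for all $x$. The spectral measure $\mu$ of $\xi$ on $\mathrm{Hom}(A,\F)$ therefore satisfies
$$\mu\{\chi\mid\chi(d(x))=1\}\le\tfrac14\cdot\tfrac{49}{64}.$$
Average over $x$ in a finite subspace $F\le Z\times Z$. Since $\chi\circ d$ has degree at most two, we get $\mu\{\chi\mid\chi\circ d|_F\ne0\}\le49/64$. Letting $F$ increase gives $\mu(\{0\})>0$. So $\pi$ has a nonzero $A$-invariant vector. This proves relative property (T), and (A2) follows.

\emph{Proof of (A3).} Let $c$ be a cocycle for the action of $\Lambda$ on $\mathcal B=\LL(A^m)$, where $m\in\{1,2\}$. By \eqref{wm}, both $\Theta_1$ and $\Theta_2$ act weakly mixingly on $\mathcal B$.

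Two $\Theta_2$-cocycles $c',c''$ that are sufficiently $\|\cdot\|_2$-close on a Kazhdan set are cohomologous. Indeed, the representation $\xi\mapsto c'_h\sigma_h(\xi)c_h''^*$ then has a nonzero invariant vector, whose modulus is constant by ergodicity.

Write $V=V_1\otimes D$, with $\Theta_2$ acting on $D$. An injective linear map $\iota\colon V_1\to V_1$ induces $\Theta_2$-equivariant embeddings $A\to A$ and $\mathcal B\to\mathcal B$, also denoted by $\iota$. It is a pointwise limit of elements $g\in\SL_\infty(V_1)\le\Lambda_1$. For $h\in\Theta_2$, we have $\sigma_g(c_h)=c_g^*c_h\sigma_h(c_g)$, and $\sigma_g(c_h)\to\iota(c_h)$. By the previous paragraph, $\iota(c)$ and $c$ are cohomologous on $\Theta_2$.

Choose $\iota_1,\iota_2$ with $V_1=\iota_1V_1\oplus\iota_2V_1$. The representation $\xi\mapsto\iota_1(c_h)\sigma_h(\xi)\iota_2(c_h)^*$ of $\Theta_2$ then has a nonzero invariant vector. We have a decomposition $A=\iota_1A\oplus\iota_2A\oplus A_3$ of $\Theta_2$-modules. So this representation is $\pi\otimes\overline\pi\otimes\pi_3$, where $\pi(h)\xi=c_h\sigma_h(\xi)$ and $\pi_3$ is the permutation representation on $\ell^2(A_3^m)$. It follows that $\pi$ has a nonzero finite dimensional subrepresentation.

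Let $(\xi_i)$ be an orthonormal basis of the latter. The function $\sum_i|\xi_i|^2$ is invariant, so the $\xi_i$ are bounded. The products $\xi_i\overline{\xi_j}$ span a finite dimensional $\sigma$-invariant space, so they are constant. Thus $\xi_1$ is a unitary that spans the subrepresentation. As $\Theta_2$ is perfect, $c_h\sigma_h(\xi_1)=\xi_1$ for all $h\in\Theta_2$.

We may therefore assume that $c=1$ on $\Theta_2$. For $g\in\Lambda_1$, the unitary $c_g$ is then $\Theta_2$-invariant, hence scalar. As $\Lambda_1$ is perfect, $c=1$ on $\Lambda_1$, and in particular on $\Theta_1$. The same argument gives $c=1$ on $\Lambda_2$. By (L2), $c=1$.
\end{proof}

\subsection{Classification of invariant bases}

The dual of $\Sym^2V$ is the compact group of symmetric bilinear forms $x$ on $V$. In characteristic two, $\zeta(v)=x(v,v)$ is linear. Consider the following functions of $x$:
$$z_v=(-1)^{\zeta(v)},\qquad b_{v,w}=(-1)^{x(v,w)},\qquad f_{v,w}=(-1)^{\zeta(v)\zeta(w)},\qquad b'_{v,w}=b_{v,w}f_{v,w}.$$
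The functions $z_v$ and $b_{v,w}$ generate the standard group basis $A^0=\Sym^2V$ of $\LL(\Sym^2V)$. The map $x\mapsto(\zeta,x+\zeta\otimes\zeta)$ is a Haar measure preserving homeomorphism onto the group of pairs consisting of a linear form and an alternating form. Hence the $z_v$ and $b'_{v,w}$ generate a second $\mathrm{GL}(V)$-invariant group basis $A^1\cong V\oplus\wedge^2V$. We record two facts.
\begin{enumerate}
\item[(i)] If $v,w$ are independent, then $b_{v,w}\notin A^1$, since $\tau(f_{v,w})=1/2$.
\item[(ii)] If $y\in A^0$ and $y'\in A^0\cup A^1$ are distinct, then $|\langle y,y'\rangle|\le1/2$. Indeed, $yy'=(-1)^P$ for a nonconstant polynomial $P$ of degree at most two.
\end{enumerate}
For a finite set $\beta\subset S$, write
$$A=\Big(\bigoplus_{s\in\beta}A^0\Big)\oplus C(\Omega\setminus\beta,\Sym^2V),$$
and let $A_\beta$ be obtained by replacing each summand $A^0$ by $A^1$. This is an invariant basis, and $\sigma_q(A_\beta)=A_{q\beta}$ for $q\in Q$. It contains $Z$, and $A_\beta/Z\cong A/Z$. Neither $Z$ nor $A/Z$ has a nontrivial invariant character, so $A_\beta\rtimes\Lambda$ is perfect.

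\begin{prop}\label{bases}
The invariant bases of $\A=\LL(A)$ are exactly the $A_\beta$. They are pairwise distinct, and $\Cc=\{\id\}$.
\end{prop}

\begin{proof}
Distinctness follows from (i). Let $A'$ be an invariant basis.

\emph{Step 1: localization.} Let $O\subset\Omega$ be clopen, and let $E\le V$ be finite dimensional or equal to $V$. Put $\A(O,E)=\LL(C(O,\Sym^2E))$. Consider the group of all $g\in C(\Omega,\SL_\infty(V))$ such that $g(s)$ fixes $E$ pointwise for every $s\in O$. By considering supports, we see that its finite orbits in $A$ are the points of $C(O,\Sym^2E)$.

In a permutation representation, the closed span of the finite dimensional subrepresentations is the closed span of the finite orbits. Applying this to both $A$ and $A'$ shows that
$$A'(O,E)=A'\cap\A(O,E)$$
is a group basis of $\A(O,E)$. It also shows that $\Cc$ preserves $\A(O,E)$.

\emph{Step 2: for each $s\in S$, the basis $A'(\{s\},V)$ is $A^0$ or $A^1$.} Note that distinct elements of $A'$ are never proportional. Taking $E=\F v$, we find that $A'$ contains $\lambda z_v$, with $\lambda=\pm1$. The sign does not depend on $v\neq0$, by (L1). Since $z_vz_w=z_{v+w}$, we have $\lambda=1$.

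Now let $E$ have basis $v,w$. The group $A'(\{s\},E)$ has order eight and contains $\{z_u\mid u\in E\}$. An element $y$ of the other coset is orthogonal to all $z_u$. So $y=b_{v,w}\,\eta(z_v,z_w)$ for some $\eta\colon\{\pm1\}^2\to\T$. The square $y^2$ is one of the $z_u$ and does not depend on the choice of $y$. It is therefore $\mathrm{GL}(E)$-invariant, which forces $y^2=1$. Thus $\eta$ takes values in $\{\pm1\}$.

Every such function is, up to sign, a character or a character times $f_{v,w}$. Hence $A'$ contains $\lambda b_{v,w}$ or $\lambda b'_{v,w}$, with $\lambda=\pm1$. By (L1), the same alternative holds, with the same sign, for all independent pairs. Both $b$ and $b'$ are multiplicative in $w$, so again $\lambda=1$. Thus $A'(\{s\},V)$ contains $A^0$ or $A^1$, and equality follows because all three are orthonormal bases.

\emph{Step 3: $A'=A_\beta$.} Let $\beta$ be the set of $s\in S$ at which $A'(\{s\},V)=A^1$. For every finite $F\subset S$, Step 1 gives
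$$A'=\Big(\prod_{s\in F}A'(\{s\},V)\Big)\times A'(\Omega\setminus F,V).$$
If $S$ is finite, we are done. In general, each $a'\in A'$ has a well defined component $a'_s$ at each $s\in S$, and
\begin{equation}\label{overlap}
|\langle a',a\rangle|\le\prod_{s\in F}|\langle a'_s,a(s)\rangle|\qquad\text{for all }a\in A.
\end{equation}
Let $a$ be the constant function $vw$, with $v,w$ independent, and choose $a'\in A'$ with $\langle a',a\rangle\ne0$. By (ii) and \eqref{overlap}, $a'_s=b_{v,w}$ for all but finitely many $s$. By (i), $\beta$ is finite.

Next, let $a\in C(\Omega\setminus\beta,\Sym^2V)$, and choose $a'\in A'(\Omega\setminus\beta,V)$ with $\langle a',a\rangle\neq0$. For $s\notin\beta$, we have $a'_s\in A^0$, so \eqref{overlap} gives $a'_s=a(s)$. Every element in the Fourier support of $a'$ then agrees with $a$ on the dense subset $S$ of $\Omega$. Hence $a'=\lambda(a)a$ for a scalar $\lambda(a)$. The function $\lambda$ is an invariant character of a quotient of $A$, so it is trivial by Proposition \ref{adm}. Thus $A'\supset A_\beta$, and equality holds.

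\emph{Step 4: the centralizer.} Let $\varphi\in\Cc$. Then $\varphi(A)$ is an invariant basis, and $\varphi$ preserves each $\A(O,E)$. Work at a point $s\in S$. Step 2 gives $\varphi(z_v)=z_v$ and, for independent $v,w$,
$$\varphi(b_{v,w})=b^\circ_{v,w}z_v^iz_w^j,$$
where $b^\circ\in\{b,b'\}$ and $i,j\in\{0,1\}$ do not depend on $(v,w)$. Multiplicativity in $w$ and in $v$ forces $i=j=0$. Since $b_{v,v+w}=z_vb_{v,w}$, whereas $b'_{v,v+w}=b'_{v,w}$, we must have $b^\circ=b$. So $\varphi$ is the identity at every $s\in S$. Consequently $\varphi(A)=A$ and $\varphi(a)(s)=a(s)$ for all $a\in A$ and $s\in S$. Hence $\varphi=\id$.
\end{proof}

The dual of $A^\flat$ consists of triples $(\zeta,\zeta',x)$, where $\zeta,\zeta'$ are linear forms and $x$ is a bilinear form on $V$. The involution $(\zeta,\zeta',x)\mapsto(\zeta,\zeta',x+\zeta\otimes\zeta')$ defines an element $\varphi_0\in\Cc$ that does not preserve $A^\flat$.

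\begin{prop}\label{flat}
The invariant bases of $\LL(A^\flat)$ are $A^\flat$ and $\varphi_0(A^\flat)$, and $\Cc=\{\id,\varphi_0\}$.
\end{prop}

\begin{proof}
Put $z_v=(-1)^{\zeta(v)}$, $z'_w=(-1)^{\zeta'(w)}$ and $b_{v,w}=(-1)^{x(v,w)}$. Let $A'$ be an invariant basis. As in Step 1, $A'$ contains a group basis of $\LL(E\oplus E'\oplus(E\otimes E'))$ for all finite dimensional $E,E'\le V$. As in Step 2, it contains all $z_v$ and $z'_w$. It also contains $b_{v,w}\,\eta(z_v,z'_w)$ for all $v,w\neq0$, with a fixed function $\eta\colon\{\pm1\}^2\to\T$.

Multiplying these elements for independent $v,v'$ and for $v+v'$ shows that
$$F(a,a',c)=\eta(a,c)\,\eta(a',c)\,\eta(aa',c)^{-1}$$
is a character of $\{\pm1\}^3$. Since $F(a,1,c)=F(1,a',c)=\eta(1,c)$, we get $F(a,a',c)=\eta(1,c)$. It follows that $\eta(1,1)=1$ and $\eta^2=1$. So $\eta$ is a character, or a character times the function $(-1)^{\zeta(v)\zeta'(w)}$. Hence $A'$ is $A^\flat$ or $\varphi_0(A^\flat)$.

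If $\varphi\in\Cc$ preserves $A^\flat$, then it fixes all $z_v$ and $z'_w$, and $\varphi(b_{v,w})=b_{v,w}z_v^i(z'_w)^j$. Multiplicativity again gives $i=j=0$, so $\varphi=\id$.
\end{proof}

\section{Wreath-like products}\label{S:WR}

We need the following construction of Chifan, Ioana, Osin and Sun.

\begin{thm}[\cite{CIOS2}]\label{CIOS}
For every countable group $\wt\Lambda$, there is a countable group $\wt W$ with normal subgroups $C\le U$ such that the following hold, where $\wt\Gamma=\wt W/C$ and $B=U/C$.
\begin{enumerate}
\item[(a)] $C=\bigoplus_IC_0$ for an infinite abelian group $C_0$. The group $\wt\Gamma$ acts on $C$ by permuting coordinates, through an action on $I$ with infinite cyclic stabilizers.
\item[(b)] $U$ is perfect and has property (T), $\wt W/U\cong\wt\Lambda$, and conjugation gives an isomorphism $\wt W\cong\Aut(U)$.
\item[(c)] $\wt\Gamma$ is a subgroup of a torsion-free group $\overline\Gamma$ that is non-elementary hyperbolic relative to a finitely generated, residually finite subgroup. Moreover, $B$ is a nontrivial normal subgroup of $\overline\Gamma$.
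\end{enumerate}
If $\wt\Lambda$ embeds in a finitely presented group, then $\overline\Gamma$ can be chosen hyperbolic.
\end{thm}

This is established in the proof of \cite[Theorem 5.5]{CIOS2}. In the notation used there, $\wt W=W_{j,R}$ for an infinite set $j$ of primes, $U=U_j$, $\wt\Gamma=K$ and $\overline\Gamma=\overline G$. That proof shows that conjugation identifies $\wt W/U$ with $\Out(U)$. Since $U$ has trivial center, (b) follows.

For the last assertion, note that the proof starts from a finitely generated, torsion-free, residually finite group, together with a normal subgroup whose quotient contains $\wt\Lambda\times\mathbb Z$. The first group becomes the peripheral subgroup. Of the normal subgroup, the proof uses only that it is the normal closure of a finite set, in order to apply \cite[Proposition 3.27]{CIOS2}. If $\wt\Lambda$ embeds in a finitely presented group, we may thus start from a free group of finite rank. Then $\overline\Gamma$ is hyperbolic by \cite[Corollary 3.9]{CIOS2}.

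From now on, fix an admissible action of $\wt\Lambda=\Lambda\rtimes Q$ on $A$, and take $\wt W$ as above. Let $W\lhd\wt W$ be the preimage of $\Lambda$, and set
$$\wt G=A\rtimes\wt W,\qquad G=A\rtimes W,\qquad\Gamma=W/C,\qquad\M=\LL(G),\qquad\Pp=\LL(A\times C).$$
Write $\Pp=\LL^\infty(Y,\mu)$, where $Y=X\times\widehat C_0^{\,I}$ and $X=\widehat A$. The group $\Gamma$ acts on $Y$ diagonally, and $B$ acts trivially on $X$.

\begin{lem}\label{groups}
\begin{enumerate}
\item[(a)] Every nontrivial element of $\wt\Gamma$ has an infinite $B$-conjugacy class. The group $\Gamma$ has no nontrivial abelian normal subgroup.
\item[(b)] The elements of $\wt G$ with finite $U$-conjugacy class are those of $A$. In particular, $\LL(U)'\cap\M=\A$.
\item[(c)] The action $\Gamma\ca Y$ is free and weakly mixing, $G$ is ICC with property (T), and $\Pp$ is a Cartan subalgebra of $\M$.
\item[(d)] If $A',A''$ are invariant bases, then every isomorphism $A'W\to A''W$ maps $A'$ onto $A''$ and $U$ onto $U$.
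\end{enumerate}
\end{lem}

\begin{proof}
(a) Nontrivial normal subgroups of $\overline\Gamma$ contain loxodromic elements and are acylindrically hyperbolic \cite[Lemma 7.1]{Os16}. The elements of $\overline\Gamma$ with finite $B$-conjugacy class form a normal subgroup. If it were nontrivial, a finite index subgroup of $B$ would centralize a loxodromic element, and $B$ would be virtually cyclic. This is impossible.

The torsion-free, acylindrically hyperbolic group $B$ has no nontrivial abelian normal subgroup \cite[Corollary 1.5]{Os16}. So an abelian normal subgroup of $\Gamma$ meets $B$ trivially. It then centralizes $B$, and hence is trivial.

(b) A nontrivial element of $C$ has finite nonempty support in $I$, so its stabilizer in $\wt\Gamma$ is virtually cyclic. In particular, its $B$-orbit is infinite. Now use (a).

(c) The kernel of $\Gamma\ca I$ is cyclic and normal, hence trivial. Since $\widehat C_0$ is non-atomic, $\Gamma\ca Y$ is free. It is weakly mixing by (A1) and (b). Thus $\Pp$ is a Cartan subalgebra and $\M$ is a factor. Finally, both $U$ and $G/U=A\rtimes\Lambda$ have property (T).

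(d) By (a), $A'\times C$ is the largest abelian normal subgroup of $A'W$, and the quotient is $\Gamma$. Inside it, $A'$ consists of the elements whose stabilizer in $\Gamma$ is not virtually cyclic. By (A1), the centralizer of $A'$ is $A'\times U$, whose commutator subgroup is $U$.
\end{proof}

\section{Cartan subalgebras and the amenable radical}

\subsection{Preliminaries on von Neumann algebras}

We use Popa's intertwining relation \cite[Theorem 2.1 and Corollary 2.3]{Po06b}. Let $\D_1\subset p\N p$ and $\D_2\subset\N$ be von Neumann subalgebras of a tracial von Neumann algebra $\N$, and let $\mathcal G$ be any group of unitaries generating $\D_1$. Then $\D_1\not\prec\D_2$ if and only if there are $u_n\in\mathcal G$ with $\|E_{\D_2}(xu_ny)\|_2\to0$ for all $x,y\in\N$. We write $\D_1\prec^{\rm s}\D_2$ if $\D_1z\prec\D_2$ for every nonzero projection $z\in\D_1'\cap p\N p$.

For unital subalgebras, $\D_1\prec\D_2$ implies $\D_2'\cap\N\prec\D_1'\cap\N$ \cite[Lemma 3.5]{Va08}. Two Cartan subalgebras of a II$_1$ factor are unitarily conjugate as soon as one intertwines into the other \cite[Theorem A.1]{Po06a}. We also need three deeper results.

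\begin{thm}[Popa--Vaes \cite{PV14}; see {\cite[Theorem 6.4(a)]{CIOS2}}]\label{PV}
Let $\delta$ be a homomorphism from a countable group $H$ onto a non-elementary subgroup of a hyperbolic group. Let $\D\subset\LL(H)$ be amenable. Suppose that the von Neumann algebra generated by the normalizer of $\D$ contains a property (T) subfactor $\N$ with $\N\not\prec\LL(\ker\delta)$. Then $\D\prec^{\rm s}\LL(\ker\delta)$.
\end{thm}

\begin{thm}[Popa {\cite[Theorem 5.2]{Po07b}}]\label{CSR}
Let a property (T) group $K$ act on a countable set $J$ with infinite orbits. Let $K\ca X_1$ be a probability measure preserving action, and let $X_0$ be a non-atomic standard probability space. Every cocycle for $K\ca X_1\times X_0^J$, with values in $\T$ or in a countable group, is cohomologous to one that depends only on the $X_1$-coordinate.
\end{thm}

\begin{thm}[Ioana--Popa--Vaes {\cite[Theorem 3.3]{IPV13}}]\label{IPV}
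Let $\Sigma$ be a countable group, and let $z\in\LL(\Sigma)\ot\LL(\Sigma)$ be a unitary. Suppose that $z$ is proportional to its flip, and that $(\Delta\otimes\id)(z)(z\otimes1)$ is proportional to $(\id\otimes\Delta)(z)(1\otimes z)$. Then $z=\Delta(w^*)(w\otimes w)$ for a unitary $w\in\LL(\Sigma)$.
\end{thm}

The next two lemmas are known to experts. The first repeats an argument from the proof of \cite[Theorem 7.5]{CIOS2}.

\begin{lem}\label{unique}
The factor $\M$ of Section \ref{S:WR} has a unique Cartan subalgebra up to unitary conjugacy. By amplification, so do its corners.
\end{lem}

\begin{proof}
Let $\D\subset\M$ be a Cartan subalgebra. The group $\Gamma$ is ICC, has property (T), and is not parabolic in $\overline\Gamma$. By \cite[Lemma 3.31]{CIOS2}, it has a normal subgroup $\Gamma_0$ such that $\Gamma/\Gamma_0$ is a non-elementary subgroup of a hyperbolic group. Moreover, $\Gamma_0$ is trivial or a free product of two groups of orders at least $2$ and $3$. Let $T\lhd G$ be its preimage. Theorem \ref{PV} gives $\D\prec\LL(T)$. If $\Gamma_0$ is trivial, we are done.

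Otherwise, by \cite[Proposition 3.6]{CIK15}, a corner of $\D$ is unitarily conjugate to $\D_0q'$. Here $\D_0$ is a maximal abelian subalgebra of a corner of $\LL(T)$ whose normalizer generates a finite index subalgebra, and $q'$ is a projection commuting with $\D_0$. As $T/(A\times C)$ is a free product, \cite[Theorem 6.4(c)]{CIOS2} gives $\D_0\prec^{\rm s}\Pp$. Hence $\D\prec\Pp$.
\end{proof}

\begin{lem}\label{into}
Let $\mathcal B$ be a Cartan subalgebra of a II$_1$ factor $\N$, and let $\D\subset\N$ be abelian with $\D\prec^{\rm s}\mathcal B$. Then $\D$ can be unitarily conjugated into $\mathcal B$.
\end{lem}

\begin{proof}
Under each nonzero projection of $\D'\cap\N$, intertwining provides a nonzero partial isometry $v$ and a homomorphism $\psi\colon\D\to\mathcal Bq$ with $vx=\psi(x)v$ for $x\in\D$. The algebra $\psi(\D)'\cap q\N q$ contains $vv^*$ and the maximal abelian subalgebra $\mathcal Bq$. Inside it, $vv^*$ is equivalent to a projection of $\mathcal Bq$ \cite{Ka84}. So we may assume that $vv^*\in\mathcal B$.

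By maximality, there are such partial isometries $v_i$ with $\sum_iv_i^*v_i=1$. Projections of $\mathcal B$ of equal trace are conjugate under its normalizer, so we can arrange that $\sum_iv_iv_i^*=1$. Then $\sum_iv_i$ is the required unitary.
\end{proof}

\subsection{Proof of Theorem \ref{radical}}

In this subsection, $\Pp$ is the Cartan subalgebra of $\N=\LL(H)$ from Theorem \ref{radical}. Fix a unitary $w\in\N\ot\N$ with $w\Delta(\Pp)w^*\subset\Pp\ot\Pp$. We begin with an observation:
\begin{equation}\label{star}
\text{if $K\le H$ and $\Pp\prec\LL(K)$, then the centralizer $C_H(K)$ is amenable.}
\end{equation}
Indeed, passing to commutants gives $\LL(C_H(K))\prec\Pp$. So $\LL(C_H(K))$ has a type I direct summand, which forces $C_H(K)$ to be amenable.

Let $\pi$ be the conjugation representation of $H$ on $\ell^2(H)$. Equip $\wt\N=\N\ot\mathbb B(\ell^2(H))$ with its natural trace $\Tr$. Define $\Delta_\pi\colon\N\to\wt\N$ by $\Delta_\pi(v_h)=v_h\otimes\pi(h)$. Let $f$ be the supremum of the finite trace projections in $\Delta_\pi(\Pp)'\cap\wt\N$. Since $\Pp$ is regular, $f$ commutes with $\Delta_\pi(\N)$.

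\begin{proof}[Step 1: $f=1\otimes T$ for a projection $T$ commuting with $\pi(H)$]
Put $\rho=(\id\otimes\Delta_\pi)\Delta=(\Delta\otimes\id)\Delta_\pi$ and $w'=(\id\otimes\Delta_\pi)(w)$. Let $e\in\Delta_\pi(\Pp)'\cap\wt\N$ be a projection of finite trace. Then $e'=w'^*(1\otimes e)w'$ has finite trace and commutes with $\rho(\Pp)$. The same holds for the image of $e'$ under the trace preserving conditional expectation onto $(\Delta\otimes\id)(\wt\N)$. That image is therefore supported under $(\Delta\otimes\id)(f)$, and so $e'\le(\Delta\otimes\id)(f)$.

Take the supremum over $e$. As $1\otimes f$ commutes with $w'$, we get $1\otimes f\le(\Delta\otimes\id)(f)$. Both sides have the same image under the faithful map $\tau\otimes\tau\otimes\id$, so they are equal. Applying $\tau\otimes\id\otimes\id$ gives $f=1\otimes T$. Finally, $T$ commutes with $\pi(H)$ because $f$ commutes with $\Delta_\pi(\N)$.
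\end{proof}

Let $J=\{j\in H\mid T\delta_j\ne0\}$. This set is conjugation invariant, and $T\ell^2(H)\subset\ell^2(J)$. For $u\in\sU(\Pp)$, let $\mu_u(h)=|\tau(uv_h^*)|^2$. This is a probability measure on $H$.

\begin{proof}[Step 2: $J\subset\Sigma$]
Let $\xi\in T\ell^2(H)$ and $\varepsilon>0$. Choose a finite trace projection $e\in\Delta_\pi(\Pp)'\cap\wt\N$ with $\|(1-e)(1\otimes\xi)\|<\varepsilon$. For a finite set $F\subset H$, let $p_F=1\otimes1_{H\setminus F}$. For all $u\in\sU(\Pp)$, we have
$$\Big(\sum_h\mu_u(h)\|1_{H\setminus F}\,\pi(h)\xi\|^2\Big)^{1/2}=\|p_F\Delta_\pi(u)(1\otimes\xi)\|\le\varepsilon+\|p_Fe\|_{2,\Tr}\,\|\xi\|.$$
So the left side tends to zero as $F$ increases, uniformly in $u$. For $j\in J$, take $\xi=T\delta_j$. Since $\xi(j)\ne0$, we obtain
$$\lim_F\ \sup_u\ \mu_u\{h\mid hjh^{-1}\notin F\}=0.$$

Let $j_1,\dots,j_m\in J$, and let $K$ be their common centralizer. There is a finite set $F$ such that $\{h\mid hj_ih^{-1}\in F\text{ for all }i\}$ has $\mu_u$-measure at least $1/2$, for every $u$. This set is a finite union of left cosets of $K$. Hence $\Pp\prec\LL(K)$, and \eqref{star} shows that $\langle j_1,\dots,j_m\rangle$ is amenable. Thus $J$ generates an amenable normal subgroup.
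\end{proof}

\begin{proof}[Step 3: $\Pp\prec\LL(\Sigma)$]
Identify $\ell^2(H\times H)$ with $\LL^2(\N)\otimes\ell^2(H)$ through $\delta_{(jk,k)}\mapsto v_k\otimes\delta_j$. Left multiplication by $\Delta(y)$ becomes $\Delta_\pi(y)$. Right multiplication by $\Delta(y)$ becomes right multiplication by $y$ on $\LL^2(\N)$.

Let $x\in\Delta(\Pp)'\cap(\N\ot\N)$. Then $y\mapsto x\Delta(y)$ defines a bounded right $\N$-module map $t\colon\LL^2(\N)\to\LL^2(\N)\otimes\ell^2(H)$, and $tu=\Delta_\pi(u)t$ for $u\in\Pp$. So $tt^*\in\Delta_\pi(\Pp)'\cap\wt\N$ and $\Tr(tt^*)=\|x\|_2^2<\infty$. It follows that the range of $t$ lies under $f$. By Steps 1 and 2, $x\in\LL(H_1)$, where
$$H_1=\{(h,k)\in H\times H\mid hk^{-1}\in\Sigma\}.$$
In particular, $w^*(\Pp\otimes1)w\subset\LL(H_1)$.

Suppose that $\Pp\not\prec\LL(\Sigma)$. Then there are $u_n\in\sU(\Pp)$ such that $\mu_{u_n}(h\Sigma)\to0$ for all $h\in H$. For $a,b,c,d\in H$, we get
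$$\big\|E_{\LL(H_1)}\big((v_a\otimes v_b)(u_n\otimes1)(v_c\otimes v_d)\big)\big\|_2^2=\mu_{u_n}(a^{-1}\Sigma bdc^{-1})\longrightarrow0.$$
Thus $\Pp\otimes1\not\prec\LL(H_1)$, a contradiction.
\end{proof}

\begin{proof}[Step 4: $\LL(\Sigma)'\cap\N\subset\LL(\Sigma)$]
Let $\Sigma_1\lhd H$ consist of the elements with finite $\Sigma$-conjugacy class. Then $\LL(\Sigma)'\cap\N\subset\LL(\Sigma_1)$. Each finitely generated subgroup of $\Sigma_1$ centralizes a finite index subgroup $K\le\Sigma$. By Step 3, $\Pp\prec\LL(K)$. So \eqref{star} shows that $\Sigma_1$ is amenable, and therefore $\Sigma_1\le\Sigma$.
\end{proof}

\section{Outer automorphisms and group bases}

We return to the notation of Section \ref{S:WR}.

\subsection{Recovering the wreath-like product}

\begin{lem}\label{OE}
Let $Y_0\subset Y$ have positive measure. Suppose that a countable group $K$ acts freely on $Y_0$, with $Ky=\Gamma y\cap Y_0$ almost everywhere. Then $\mu(Y_0)=1$. Moreover, there are an isomorphism $\delta\colon\Gamma\to K$ and an element $r$ of the full group of $\Gamma\ca Y$ such that $r(\gamma y)=\delta(\gamma)r(y)$.
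\end{lem}

\begin{proof}
Choose a measurable map $r\colon Y\to Y_0$ with $r(y)\in\Gamma y$. Define a cocycle $c$ by $r(\gamma y)=c(\gamma,y)r(y)$. Multiplying $r$ by a $K$-valued function replaces $c$ by a cohomologous cocycle. By Theorem \ref{CSR}, we may thus assume that $c(\gamma,y)=c(\gamma,x)$ depends only on the coordinate $x\in X$.

Since $B$ acts trivially on $X$, the map $\delta_x=c(\cdot,x)|_B$ is a homomorphism, and
\begin{equation}\label{equiv}
\delta_{\gamma x}(\gamma b\gamma^{-1})=c(\gamma,x)\,\delta_x(b)\,c(\gamma,x)^{-1}.
\end{equation}
As $B$ is finitely generated, $\mathrm{Hom}(B,K)$ is countable. By \eqref{equiv} and weak mixing of $\Gamma\ca X$, the $K$-conjugacy class of $\delta_x$ is constant. After modifying $r$ by a function of $x$, we have $\delta_x=\delta$ for almost all $x$. Thus $r(by)=\delta(b)r(y)$ for $b\in B$.

We claim that $r$ is injective. Since $r(y)\in\Gamma y$, we have $\int|r^{-1}(y)|\,d\mu(y)=1$. So the $B$-invariant sets $Y_k=\{y\mid|r^{-1}(r(y))|\le k\}$ exhaust $Y$. The function
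$$\gamma\longmapsto\mu\{y\in Y_k\mid r(\gamma y)=r(y)\}$$
is summable and invariant under conjugation by $B$. By Lemma \ref{groups}(a), it vanishes for $\gamma\ne1$. This proves the claim. Hence $r$ preserves $\mu$, so $\mu(Y_0)=1$ and $r$ belongs to the full group.

Conjugating the action of $K$ by $r$, we may assume that $r=\id$. Then $\delta(b)$ acts as $b$. If $h\in K$ centralizes $\delta(B)$, the function $\gamma\mapsto\mu\{y\mid hy=\gamma y\}$ is again summable and invariant under conjugation by $B$. So $h=1$. It now follows from \eqref{equiv} that $c(\gamma,x)$ does not depend on $x$. Thus $c$ is a homomorphism extending $\delta$. It is bijective because both actions are free and have the same orbits.
\end{proof}

\begin{prop}\label{recover}
Let $p\in\M$ be a nonzero projection, and let $H$ be a group basis of $p\M p$. Suppose that $H$ has a normal subgroup $\Sigma$ such that $\LL(\Sigma)$ is of type I and $\LL(\Sigma)'\cap p\M p\subset\LL(\Sigma)$. Then $p=1$, and $H$ is unitarily conjugate to $A'W$ for an invariant basis $A'$.
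\end{prop}

\begin{proof}
Let $\LL^\infty(Y_0)$ be the center of $\LL(\Sigma)$, and put $K=H/\Sigma$. Since $p\M p$ is a factor, $K\ca Y_0$ is ergodic and $\LL(\Sigma)\cong\mathbb M_n(\LL^\infty(Y_0))$ for some $n$. The action is also free. Indeed, if $h\notin\Sigma$ fixed a set of positive measure pointwise, then $\Ad v_h$ would be inner on a direct summand of $\LL(\Sigma)$. This would produce a nonzero element of $\LL(\Sigma)v_h$ commuting with $\LL(\Sigma)$.

Let $e\in\LL(\Sigma)$ be an abelian projection with full central support. Then $\tau(e)=\tau(p)/n$, and $\LL^\infty(Y_0)e$ is a Cartan subalgebra of $e\M e$ whose equivalence relation is that of $K\ca Y_0$. By Lemma \ref{unique}, after a unitary conjugation we have $e\in\Pp$ and $\LL^\infty(Y_0)e=\Pp e$. Lemma \ref{OE} now gives $e=1$. Hence $p=1$, $n=1$ and $\LL(\Sigma)=\Pp$.

Conjugate $H$ further by a unitary implementing the map $r$ of Lemma \ref{OE}. Then, for each $g\in W$, there is $h\in H$ such that $u_g$ and $v_h$ induce the same automorphism of $\Pp$. Thus $u_g\in\sU(\Pp)v_h$.

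Let $\Delta$ be the comultiplication of $H$. It maps $\Pp$ into $\Pp\ot\Pp$. Therefore
$$\omega_g=\Delta(u_g)(u_g\otimes u_g)^*,\qquad g\in W,$$
is a $1$-cocycle for $W\ca\Pp\ot\Pp$. The group $W$ has property (T). By Theorem \ref{CSR}, $\omega$ is cohomologous to a cocycle with values in $\A\ot\A$. The latter is trivial on $U$, because $U$ is perfect and acts trivially on $\A$. So it factors through $\Lambda$, and it is a coboundary by (A3). We conclude that there is a unitary $z\in\Pp\ot\Pp$ with
$$\Delta(u_g)=z(u_g\otimes u_g)z^*\qquad\text{for all }g\in W.$$

The map $\Delta$ is cocommutative and coassociative, and $W\ca\Pp$ is weakly mixing. Hence $z$ satisfies the hypotheses of Theorem \ref{IPV}. Write $z=\Delta(w^*)(w\otimes w)$, with $w\in\sU(\Pp)$. Then $\Delta(wu_gw^*)=wu_gw^*\otimes wu_gw^*$, which means that $wu_gw^*\in H$. After conjugating by $w^*$, we have $W\le H$.

Conjugation by $U$ now permutes both orthonormal bases $G$ and $H$. Their finite orbits span the same subspace, which is $\LL^2(\A)$ by Lemma \ref{groups}(b). So $A'=H\cap\A$ is a group basis of $\A$, and it is normalized by $W$. Finally, $A'W\subset H$ is already an orthonormal basis of $\LL^2(\M)$. Thus $H=A'W$.
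\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{reduction}]
The group $\wt W$ acts on $G$, and hence on $\M$, by conjugation. We denote this action by $\alpha$. The group $\Cc$ acts on $\M=\A\rtimes W$, fixing $W$ pointwise. Together they give a homomorphism $\Phi\colon\Cc\rtimes Q\to\Out(\M)$, for which $A'\mapsto[A'W]$ is equivariant. We first note the following.
\begin{equation}\label{inner}
\parbox{0.85\textwidth}{If $x\in\sU(\M)$ and $w\in\wt W$ satisfy $\Ad x=\alpha_w$ on $\LL(U)$, then $w\in W$ and $x\in\A u_w$.}
\end{equation}
Indeed, $u_{wgw^{-1}}xu_g^*=x$ for all $g\in U$. So for each $y$ in the Fourier support of $x$, the element $w^{-1}y\in\wt G$ has a finite $U$-conjugacy class. By Lemma \ref{groups}(b), $y\in wA=Aw$. Since $y\in G$, we get $w\in W$.

(a) If $p\M p\cong\M$, apply Proposition \ref{recover} to the resulting copies of $G$ and $A\times C$. It gives $p=1$. Hence $\mathcal F(\M)=\{1\}$.

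Suppose that $\varphi\circ\alpha_w=\Ad x$, with $\varphi\in\Cc$ and $w\in\wt W$. By \eqref{inner}, $w\in W$ and $x\in\A u_w$. Then $\varphi$ is the identity on the abelian algebra $\A$. So $\Phi$ is injective.

Let $\theta\in\Aut(\M)$. By Proposition \ref{recover}, after composing $\theta$ with an inner automorphism, we have $\theta(G)=A'W$. By Lemma \ref{groups}(d), $\theta(U)=U$ and $\theta(\A)=\A$. Since $\Aut(U)=\wt W$, after composing with some $\alpha_w$ we may assume that $\theta$ fixes $U$ pointwise. For $g\in W$, the unitary $\theta(u_g)u_g^*$ then commutes with $\LL(U)$, so it lies in $\A$. These unitaries form a cocycle that is trivial on $U$. It is a coboundary by (A3). After one more inner perturbation, $\theta$ fixes $W$ pointwise, and so $\theta\in\Cc$. Thus $\Phi$ is surjective.

(b) Suppose that $x(A'W)x^*=A''W$. By Lemma \ref{groups}(d), $xA'x^*=A''$ and $\Ad x$ restricts to an automorphism of $U$. By Theorem \ref{CIOS}(b) and \eqref{inner}, $x\in\A u_w$ for some $w\in W$. Hence $A''=xA'x^*=A'$.

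(c) In this case, $\Gamma$ is a non-elementary subgroup of a hyperbolic group. Let $H$ be any group basis of $\M$, with comultiplication $\Delta$ and amenable radical $\Sigma$.

Since $\M\not\prec\Pp$, there are $h_n\in H$ with $\|E_\Pp(xv_{h_n}y)\|_2\to0$ for all $x,y\in\M$. The unitaries $v_{h_n}\otimes v_{h_n}$ show that $\Delta(\M)\not\prec\M\ot\Pp$. Moreover, $\Delta(\Pp)$ is regular in the property (T) factor $\Delta(\M)$. Apply Theorem \ref{PV} to the map $G\times G\to\Gamma$ given by the second coordinate. We get $\Delta(\Pp)\prec^{\rm s}\M\ot\Pp$. By symmetry, $\Delta(\Pp)\prec^{\rm s}\Pp\ot\M$. These two regular subalgebras form a commuting square, so $\Delta(\Pp)\prec^{\rm s}\Pp\ot\Pp$ by \cite[Lemma 2.8]{DHI19}.

Lemma \ref{into} and Theorem \ref{radical} now give $\LL(\Sigma)'\cap\M\subset\LL(\Sigma)$. The algebra $\LL(\Sigma)$ is amenable and regular in $\M$. So Theorem \ref{PV} gives $\LL(\Sigma)\prec^{\rm s}\Pp$, and therefore $\LL(\Sigma)$ is of type I. By Proposition \ref{recover}, $[H]=[A'W]$ for an invariant basis $A'$.
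\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{adm}, Theorem \ref{reduction} applies to $A=C(\Omega,\Sym^2V)$. Put $G_\beta=A_\beta W$. This group is perfect, since $U$ and $A_\beta\rtimes\Lambda$ are. Parts (a) and (b) follow from Proposition \ref{bases}.

Suppose that $Q$ and $S$ are finite. Then $R=\F^S\otimes R_0\otimes R_0$. The algebra generated by $t$ and $t^*$ has the basis $(t^it^{*j})_{i,j\ge0}$, and products are computed from $t^*t=1$. Hence the finitely generated group $\Lambda\rtimes Q$ has solvable word problem. By Higman's theorem \cite{Hi61}, it embeds in a finitely presented group. This proves (c).
\end{proof}

Every group basis of a II$_1$ factor with property (T) is an ICC group with property (T) \cite{CJ85}. The remaining statements now follow from \eqref{dict}.

\begin{proof}[Proof of Theorem \ref{A} and Corollary \ref{family}]
For the theorem, apply Theorem \ref{main} to $S=Q/Q_0$, and take $G=G_\beta$ with $\beta=\{Q_0\}$. The stabilizer of $[G_\beta]$ in $\Out(\M)\cong Q$ is $Q_0$. For the corollary, take $Q=\bigoplus_nQ_n$ and $S=\bigsqcup_nQ/Q_n$, and let $G_n=G_{\{Q_n\}}$.
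\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
For (a), apply Theorem \ref{reduction} to $A^\flat$, and let $G=A^\flat\rtimes W$. As above, this group is perfect and $\Lambda$ embeds in a finitely presented group. By Proposition \ref{flat}, $\mathfrak B(\M)$ has two elements, and $\Out(\M)\cong\mathbb Z/2\mathbb Z$ exchanges them. There is one orbit, with trivial stabilizers. So $G$ is W$^*$-superrigid and $\Out(G)=\{1\}$.

For (b), apply Theorem \ref{main} with $Q$ trivial and $S$ a single point, and let $G'=G_\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The case $n=1$ is contained in Theorem \ref{C}(a). For $n\ge2$, let $S$ have $n-1$ elements, and let $Q$ be its full symmetric group. Then $Q$ has exactly $n$ orbits on the subsets of $S$. By Theorem \ref{main}(c), exactly $n$ groups have von Neumann algebra $\M$.
\end{proof}

\end{document}
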